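\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
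\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Conf}{\op{Conf}}
\newcommand{\GQ}{G_{\Q}}
\newcommand{\Gp}{G_{\{p\}}}

\begin{document}

\title[Geometric Galois representations ramified at one prime]{Geometric Galois representations ramified at one prime and with open image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We prove that for infinitely many $n$ there is a representation $\op{Gal}(\bar\Q/\Q)\to \op{GL}_n(\Z_p)$ which has open image, is unramified outside $\{p,\infty\}$, and occurs in the \'etale cohomology of a smooth projective variety over $\Q$. Greenberg, Ray and Maire obtained the first two properties by Galois theoretic methods. Katz obtained the first and the third from Hilbert's irreducibility theorem, which gives no control on ramification. Our main tool is a substitute for Hilbert's theorem which introduces no new ramified primes.
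\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $n>1$ an integer. A $p$-adic form of the inverse Galois problem asks for continuous representations of $\GQ=\op{Gal}(\bar\Q/\Q)$ with open image in $\op{GL}_n(\Z_p)$. The determinant of such a representation must ramify at $p$. The least possible ramification is therefore attained by representations of $\Gp$, the Galois group of the maximal extension of $\Q$ unramified outside $\{p,\infty\}$.

Say that an irreducible representation over $\Q_p$ \emph{comes from geometry} if it is a subquotient of $H^w(X_{\bar\Q},\Q_p)$ for a smooth projective variety $X/\Q$. It is then de Rham at $p$ and pure of weight $w$. For $n=2$, the representation attached to Ramanujan's form $\Delta$ has open image, factors through $\Gp$, and comes from geometry. For $n\geq 3$ the familiar geometric representations carry an equivariant pairing, so their image is not open.

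Two lines of work address the case $n\geq3$. The first gives up geometric origin. Greenberg \cite{Gr} constructed representations of $\Gp$ with open image for regular primes $p\geq 4\lfloor n/2\rfloor+1$. Ray \cite{Ra21,Ra22} lifted diagonal representations by deformation theory, and reached all $n$ and all $p\geq 7$, assuming a weak form of Vandiver's conjecture when $p\equiv1\bmod 4$. Maire \cite{Ma} treated all odd $p$, allowing ramification at $2$ when $p\equiv 1\bmod 4$. Recently Ray \cite{Ra26} has removed the remaining hypotheses for odd $p$. These constructions give no reason for the representations to be de Rham.

The second line gives up control of ramification. Katz \cite{Ka19} used cyclic covers of curves and Hilbert's irreducibility theorem to obtain representations of $\GQ$ which come from geometry and have open image, for even $n\geq6$ and for $p\equiv 1\bmod 3$ or $p\equiv1\bmod 4$. See \cite{Ne} for related results modulo $p$. The difficulty of combining the two lines is pointed out in the introduction of \cite{Ra26}, and it suggests the following geometric form of \cite[Question 1.1]{Ra22}.

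\begin{question}\label{question}
Let $p$ be a prime. Are there representations $\Gp\to\op{GL}_n(\Z_p)$ with $n\geq3$ which have open image and come from geometry? Can $n$ be arbitrarily large?
\end{question}

There are two obstacles. The first is that Hilbert's theorem needs many parameter values, whereas $\PP^1\smallsetminus\{0,1,\infty\}$ has three points over $\Z[1/2]$ and none over $\Z[1/p]$ for odd $p$. The second is that self-duality has to be broken by a non-real field of coefficients which embeds in $\Q_p$. Cyclic covers of $p$-power degree do not supply one, and cyclic covers of other degrees usually have other bad primes.

\subsection{Statement of the main result}
We answer Question \ref{question} affirmatively for every prime, including $2$.

\begin{theorem*}[Theorem \ref{main thm}]
Let $p$ be a prime. For infinitely many $n$ there is a continuous representation $\rho:\GQ\to\op{GL}_n(\Z_p)$ which has open image, is unramified outside $\{p,\infty\}$, and comes from geometry.
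\end{theorem*}

The result is unconditional. As far as we know, it was not previously known for any single prime. In contrast with the Galois theoretic constructions, the method does not allow $n$ to be prescribed, and we do not know whether all large $n$ occur.

\subsection{Method of proof}
We first construct a lisse $\Q_p$-sheaf $\cF$ of geometric origin on $\PP^1\smallsetminus\{0,1,\infty\}$ over $\Z[1/p]$ whose monodromy contains $\op{SL}_r$, with $r\geq 3$. As in the work of Anderson and Ihara \cite{AI}, good reduction comes from using only $p$-power Kummer covers. The non-real coefficients come from the automorphism group of a Paley tournament, which acts freely on a configuration space in every characteristic. The monodromy is found by the fourth moment method of Larsen and Katz \cite{Ka05}.

By cyclotomic Hilbert irreducibility \cite{DZ,Za}, the stalks of $\cF$ at almost all $p$-power roots of unity have large Galois image. They are defined over cyclotomic fields, and the main point is to join them into a single representation of $\GQ$ with full Lie algebra. We take a hypergeometric sheaf $\cG_M$ whose local monodromy at $1$ is a transvection congruent to the identity modulo $p^M$. For a power $q$ of $p$ we then consider
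\[H^1_c\big((\Gm\smallsetminus\mu_q)_{\bar\Q},\ \cF\otimes[q]^*\cG_M\big).\]
Modulo $p^M$, and up to boundary terms, this is built from the stalks of $\cF$ along $\mu_q$ and from a module of rank less than $r$ over $\Z_p[[T]]$. Polynomial identities separate these pieces, with denominators independent of $M$. A first order calculation in $p^M$ shows that the stalks lie in the same irreducible constituent once $M$ is large.

The idea of starting from a reducible representation modulo a high power of $p$, and connecting its blocks by cocycles, is that of \cite{Ra22}. Here the deformation is supplied by geometry.

\subsection{Organization}
Section \ref{s2} collects facts on lisse sheaves and their specializations. The sheaf $\cF$ is constructed in section \ref{s3}, and its stalks at roots of unity are studied in section \ref{s4}. Section \ref{s5} establishes the congruences modulo $p^M$. In section \ref{s6} they are converted into exact statements about the Galois image. Section \ref{s7} completes the proof.

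\section{Preliminaries}\label{s2}

Fix $p$ and an embedding $\bar\Q\subset\CC$. Put
\[R=\Z[1/p],\qquad K=\Q(\mu_{p^\infty}),\qquad G=\op{Gal}(\bar\Q/K),\qquad C=\PP^1_R\smallsetminus\{0,1,\infty\}.\]
The roots of unity $\zeta_n=e^{2\pi i/n}$ trivialize Tate twists over $K$. On a torus, $[n]$ is the $n$-th power map and $\iota=[-1]$. We write $\Conf_n(S)$ for the space of ordered $n$-tuples of distinct points of $S$, and we put
\[Y_n=\Conf_n(\Gm)\simeq\Gm\times\Conf_{n-1}(C).\]

\subsection{Lisse sheaves}
A lisse sheaf on $Y$ is called \emph{pro-$p$} if $\pi_1(Y_K)$ acts on it through a pro-$p$ group.

\begin{lemma}\label{lisse}
Let $Y$ be a smooth $R$-scheme, let $D\subset\PP^1_Y$ be finite \'etale over $Y$, and let $\pi:\PP^1_Y\smallsetminus D\to Y$ be the projection. If $\cN$ is a lisse $\Q_p$-sheaf on the source, then each $R^i\pi_!\cN$ is lisse. If moreover $D$ is a union of sections and $\cN$ is pro-$p$, then $R^i\pi_!\cN$ is pro-$p$.
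\end{lemma}
\begin{proof}
The first assertion is \cite[4.7.1]{Ka80}. Tameness is automatic because the generic points of $Y$ have characteristic zero. For the second, the reduction of a lattice in $\cN$ is, over $K$, an iterated extension of constant sheaves $\F_p$, and each $R^i\pi_!\F_p$ is constant on $Y_K$.
\end{proof}

A lisse sheaf on a dense open $S\subset\mathbb A^1_\Q$ is \emph{of geometric origin} if, after shrinking $S$, it is a subquotient of $R^if_!\Q_p$ for a morphism of varieties $f:X\to S$. Varieties need not be connected.

\begin{lemma}\label{geometric}
If $\cN$ is of geometric origin, every composition factor of $H^1_c(S_{\bar\Q},\cN)$ comes from geometry.
\end{lemma}
\begin{proof}
Resolution of singularities, excision and induction on the dimension show that the composition factors of the compactly supported cohomology of any variety come from geometry.

The group $H^1_c$ of a dense open subset maps onto that of $S$. We may thus assume that all $R^jf_!\Q_p$ are lisse, and that $\cN=\cN_2/\cN_1$ with lisse $\cN_1\subset\cN_2\subset R^if_!\Q_p$. Then $H^1_c(\cN_2)$ injects into $H^1_c(R^if_!\Q_p)$, which is a quotient of $H^{i+1}_c(X_{\bar\Q},\Q_p)$. The cokernel of $H^1_c(\cN_2)\to H^1_c(\cN)$ injects into $H^2_c(\cN_1)$. For $s\in S(\Q)$, the latter is a subquotient of $H^{i+2}_c((X_s\times\mathbb A^1)_{\bar\Q},\Q_p)$.
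\end{proof}

\subsection{Hypergeometric sheaves}
Let $\gamma_0$ and $\gamma_1$ be the standard loops around $0$ and $1$ in $C(\CC)$, based near $1$. Write $\Phi_Q$ for the $Q$-th cyclotomic polynomial.

\begin{lemma}\label{hyper}
Let $Q>1$ be a power of $p$, and let $s\geq1$ be such that $h=s\varphi(Q)$ is even. There is a lisse pro-$p$ $\Q_p$-sheaf $\cH(Q,s)$ of rank $h$ on $C$ with the following properties.
\begin{enumerate}
\item The underlying local system is absolutely irreducible and has a $\Z$-form.
\item The loop $\gamma_0$ acts by a single unipotent Jordan block, $\gamma_1$ acts by a transvection, and $\gamma_1\gamma_0$ has characteristic polynomial $\Phi_Q^s$.
\item A shift of $\cH(Q,s)$ is a direct summand of a complex $Rf_!\Q_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $d=\varphi(Q)$. A faithful character $\psi$ of $\mu_Q$ and the cover $y^Q=1-x$ define a rank one sheaf $\cL_\psi$. On $C^h$, take the direct sum of the sheaves $\cL_{\psi_1}\boxtimes\dots\boxtimes\cL_{\psi_h}$ over those tuples in which each of the $s$ consecutive blocks of length $d$ contains every faithful character once. This set of tuples is Galois stable. So the sum is defined over $R$, with rational coefficients, as a summand of the direct image of the constant sheaf under a Kummer cover.

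Take its direct image with compact supports under the multiplication $C^h\to\Gm$, restrict to $C$, and take invariants under $S_d^s$. This group permutes the tuples simply transitively. Over $\CC$ the result is therefore the convolution of the $\cL_{\psi_i}$ for a single tuple. By \cite[Theorem 5.3.1]{Ka90} it is concentrated in one degree, where it is the irreducible hypergeometric local system attached to $(X-1)^h$ and $\Phi_Q^s$. For such a system $\gamma_0$ has one Jordan block and $\gamma_1-1$ has rank one \cite[\S3]{BH}. Since $h$ is even, $\det\gamma_1=1$.

Finally, stratify the inverse image of $C$ in $C^h$ according to the coincidences among $1$ and the partial products $x_1\cdots x_i$. Each stratum is a space $\Conf_n(C)$, mapping to $C$ by a coordinate. Repeated use of Lemma \ref{lisse} shows that the sheaf is lisse and pro-$p$.
\end{proof}

\subsection{Specialization at roots of unity}
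We use the following theorem of Zannier, which builds on \cite{DZ}.

\begin{theorem}[{\cite[Theorem 2.1]{Za}}]\label{zannier}
Let $k$ be a number field, and let $k^c$ be obtained from $k$ by adjoining all roots of unity. Let $X\to S$ be a finite \'etale cover, defined over $k$, of a dense open $S\subset\Gm^d$. Suppose that its pullback under $[n]$ is geometrically irreducible for all $n\geq1$. Then the fibre over every torsion point of $S$ outside a finite union of proper torsion cosets is irreducible over $k^c$.
\end{theorem}

For a dense open $S\subset\mathbb G^d_{m,K}$, put $S_j=[p^j]^{-1}(S)$ and $\widetilde S=\varprojlim S_j$. The group $\pi_1(\widetilde S_{\bar\Q})$ is normal in $\pi_1(S_{\bar\Q})$, with abelian quotient. Every point of $S\cap\mu_{p^\infty}^d$ lifts to a $K$-point of $\widetilde S$.

\begin{lemma}\label{special}
Let $\cN$ be a lisse pro-$p$ sheaf on $S$. For all $\zeta\in S\cap\mu_{p^\infty}^d$ outside a finite union of proper torsion cosets, the image of $G$ in $\op{GL}(\cN_\zeta)$ contains the image of $\pi_1(\widetilde S_{\bar\Q})$.
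\end{lemma}
\begin{proof}
We use Serre's Frattini argument. Let $A$ and $A'$ be the images of $\pi_1(\widetilde S)$ and $\pi_1(\widetilde S_{\bar\Q})$. Since $A$ is a pro-$p$ Lie group, its Frattini subgroup $\Phi$ is open. The corresponding $A/\Phi$-cover descends to some $S_j$. After increasing $j$, its geometric Galois group is $A'\Phi/\Phi$.

A geometric component of this cover stays connected under pullback by powers of $[p]$. It is Galois of $p$-power degree, so it stays connected under every $[n]$. Let $D\subset A$ be the image of $G$ at a $K$-point of $\widetilde S$ above $\zeta$. Outside finitely many proper torsion cosets, Theorem \ref{zannier} gives $D\Phi\supset A'$. We always have $DA'=A$. Hence $D\Phi=A$, and so $D=A$.
\end{proof}

\section{A local system with large monodromy}\label{s3}

\begin{definition}\label{suitable}
A lisse $\Q_p$-sheaf $\cF$ of rank $r\geq3$ on $C$ is \emph{suitable} if
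\begin{enumerate}
\item it is pro-$p$,
\item its local monodromy at $1$ is unipotent,
\item the geometric monodromy of $\cF\oplus\iota^*\cF$ has Zariski dense image in $\op{PGL}_r\times\op{PGL}_r$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{seed}
There is a suitable sheaf of geometric origin.
\end{proposition}

\subsection{The construction}
Choose a prime $m\equiv-1\bmod 8p$. Then $E=\Q(\sqrt{-m})$ embeds in $\Q_p$, and we fix an embedding. The Paley tournament has vertex set $\F_m$, with an arrow $i\to j$ when $j-i$ is a nonzero square. Its automorphism group is transitive of prime degree and is not $2$-transitive. By Burnside's theorem it consists of affine maps, so it equals
\[\Gamma=\F_m\rtimes(\F_m^\times)^2.\]
This group has odd order. Over $E$, its permutation representation is $1\oplus\tau\oplus\bar\tau$, where $\tau$ is absolutely irreducible and $\tau^\vee\simeq\bar\tau\not\simeq\tau$.

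Let $\cC=\cH(p^2,1)$. Choose a power $q_0\geq8m$ of $p$ and put $N=q_0+1$. Give $Y_{m+N}$ the coordinates $(x_i)_{i\in\F_m}$ and $t_1,\dots,t_N$, and let $\pi:Y_{m+N}\to Y_N$ forget the $x_i$. Writing $\cC(u)$ for the pullback of $\cC$ by a function $u$, set
\[\cE=\bigotimes_{i\to j}\cC(x_i/x_j)\otimes\bigotimes_{i,l}\cC(x_i/t_l),\qquad \cK=(R\pi_!\cE\otimes\tau)^\Gamma.\]
The sheaf $\cE$ is equivariant for $\Gamma\times S_N$ and for the simultaneous scaling of all coordinates. By Lemma \ref{lisse}, the cohomology sheaves of $\cK$ are lisse and pro-$p$. For the moment we regard them as local systems of $E$-vector spaces on $Y_N(\CC)$.

A stalk of $\cK$ is the compactly supported cohomology of a nonzero local system on
\[\Conf_m(\CC^\times\smallsetminus\{t_1,\dots,t_N\})/\Gamma.\]
This variety is smooth and affine of dimension $m$, and has nonzero Euler characteristic. Hence $\cK\neq0$, and its top nonzero cohomology sheaf $\cR$ lies in a degree $i_0\geq m$. Replacing $\tau$ by $\bar\tau$ replaces $\cR$ by its conjugate $\bar\cR$.

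\subsection{The fourth moment}

\begin{lemma}\label{indep}
On $Y_n(\CC)$, with coordinates $u_1,\dots,u_n$, the monodromy group of $\bigoplus_{a\neq b}\cC(u_a/u_b)$ is Zariski dense in a product of symplectic groups, one for each ordered pair $(a,b)$.
\end{lemma}
\begin{proof}
The system $\cC$ is irreducible, and its monodromy contains a regular unipotent element. It is therefore irreducible under the identity component of the Zariski closure. By \cite[Theorem 6.5]{BH}, this closure is the symplectic group.

By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Ka90}, it remains to see that no two summands differ by a twist of rank one. Only $\cC(u_a/u_b)$ and $\cC(u_b/u_a)$ have non-scalar monodromy around $u_a=u_b$. Around $u_a=0$, the first has a nontrivial Jordan block and the second is semisimple.
\end{proof}

\begin{lemma}\label{conf}
Let $\cA_1,\dots,\cA_n$ be local systems on a punctured sphere $S$. Suppose that at least $b$ of them have no nonzero coinvariants. Then $H^j_c(\Conf_n(S),\boxtimes\cA_l)=0$ for $j>2n-b/2$.
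\end{lemma}
\begin{proof}
We induct on $n$. The claim is clear for $b\leq0$. Otherwise we may assume that $H^2_c(S,\cA_n)=0$. By induction and the K\"unneth formula, the cohomology of $\Conf_{n-1}(S)\times S$ vanishes above degree $2n-b/2-1/2$.

The complement of $\Conf_n(S)$ in this product consists of $n-1$ disjoint copies of $\Conf_{n-1}(S)$. On each of them one $\cA_l$ is replaced by $\cA_l\otimes\cA_n$, so at least $b-2$ of the factors have no coinvariants. Their cohomology vanishes above degree $2n-b/2-1$. The excision sequence gives the result.
\end{proof}

\begin{lemma}\label{moment}
Let each of $\cR_1,\dots,\cR_4$ be one of $\cR,\bar\cR,\iota^*\cR,\iota^*\bar\cR$. The dimension of the coinvariants of $\cR_1\otimes\dots\otimes\cR_4$ is at most the number of ways of dividing the four factors into two pairs, each labelled $\{\cR,\bar\cR\}$ or $\{\iota^*\cR,\iota^*\bar\cR\}$.
\end{lemma}
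\begin{proof}
Let $\cK_a=(R\pi_!\cE_a\otimes\tau_a)^\Gamma$ be the complex with top cohomology $\cR_a$. Here $\cE_a\in\{\cE,\iota^*\cE\}$ and $\tau_a\in\{\tau,\bar\tau\}$. Let $P\subset Y_m^4\times Y_N$ be the fourfold fibre product of $\pi$. The space of coinvariants is
\[H_c^{2N+4i_0}\Big(Y_N,\bigotimes\cK_a\Big)=\Big(H_c^{2N+4i_0}\big(P,\textstyle\bigotimes\cE_a\big)\otimes\tau_1\otimes\dots\otimes\tau_4\Big)^{\Gamma^4}.\]

The fibre of $P$ over $x\in Y_m^4$ is $\Conf_N(S_x)$, where $S_x$ is the complement in $\CC^\times$ of the $4m$ coordinates of $x$. Up to a constant factor, the sheaf on this fibre has the form $\cA_x^{\boxtimes N}$. Suppose that some value $u$ occurs only once among the coordinates. Then $\cA_x$ is the tensor product of an irreducible system ramified at $u$ and a system unramified at $u$, so it has no coinvariants. By Lemma \ref{conf}, the open part of $P$ lying over such $x$ has cohomology only in degrees at most $8m+3N/2$. This is less than $2N+4m$.

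The rest of $P$ has dimension at most $2m+N$. So the group in question vanishes if $i_0>m$. If $i_0=m$, only the strata of dimension $2m+N$ contribute. They are copies of $Y_{2m+N}$, indexed by perfect matchings of the $4m$ coordinates, and each contributes the coinvariants of its sheaf.

On such a stratum the sheaf is a tensor product of systems $\cC(u/u')$, each ordered pair of variables occurring at most twice. By Lemma \ref{indep}, the coinvariants vanish if some ordered pair occurs exactly once, and form a line otherwise. Suppose that they form a line. The factors involving the $t_l$ show that matched coordinates belong to copies $a,b$ of $Y_m$ with $\cE_a=\cE_b$. Any two coordinates of one copy are joined by an arrow, so their partners lie in a single copy and are joined in the same direction. Thus the matching divides the four copies into two pairs, and identifies the members of each pair by an element of $\Gamma$.

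For a given division into pairs, $\Gamma^4$ permutes these matchings transitively, with stabilizer a diagonal $\Gamma^2$. The stabilizer has odd order and the line is defined over $\Q$, so it acts trivially on the line. The division $\{a,b\},\{c,d\}$ therefore contributes $(\tau_a\otimes\tau_b)^\Gamma\otimes(\tau_c\otimes\tau_d)^\Gamma$. The lemma follows.
\end{proof}

Let $\cP$ be the maximal semisimple quotient of $\cR$, and let $r$ be its rank.

\begin{lemma}\label{big}
We have $r\geq3$. On each fibre of the map $Y_N\to Y_{N-1}$ which forgets $t_1$, the monodromy of $\cP\oplus\iota^*\cP$ is Zariski dense in $\op{PGL}_r^2$.
\end{lemma}
\begin{proof}
By Hodge theory, each simple factor of $\cP_\CC$ is, on a dense open set, a summand of a polarizable variation of Hodge structure. It therefore preserves a nondegenerate hermitian form \cite[Proposition 1.13]{De}. Hence $\bar\cP\simeq\cP^\vee$.

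The monodromy preserves an $\mathcal O_E$-lattice, so $\det\cP$ takes values in $\{\pm1\}$. If $r\leq2$, then $\cP^{\otimes4}$ would have nonzero coinvariants, contrary to Lemma \ref{moment}. So $r\geq3$.

The same lemma shows that $\op{End}(\cP)^{\otimes2}$ has at most two independent invariants. Thus the trace zero part $\op{Ad}^0\cP$ is absolutely irreducible, and so is $\cP$. It follows that the Zariski closure of the monodromy group is finite or contains $\op{SL}_r$. If it were finite it would be a $p$-group. Then $r$ and $r^2-1$ would both be powers of $p$, which is impossible.

Next, Lemma \ref{moment} shows that $\op{End}(\cP)\otimes\iota^*\op{End}(\cP)$ has only one invariant up to scalars. So $\op{Ad}^0\cP\not\simeq\iota^*\op{Ad}^0\cP$. By Goursat's lemma, $\pi_1(Y_N)$ has dense image in $\op{PGL}_r^2$.

Let $\Pi_l\subset\pi_1(Y_N)$ be the image of the fundamental group of a fibre of the map forgetting $t_l$. These subgroups are normal. They generate $\pi_1(Y_N)$, since every meridian lies in one of them. So one of them has dense image in $\op{PGL}(\cP)$, and by $S_N$-equivariance all of them do. The closure of $\Pi_1$ in $\op{PGL}_r^2$ is thus normal and maps onto both factors. It is therefore the whole group.
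\end{proof}

\begin{lemma}\label{unip}
The monodromy of $R^i\pi_!\cE$ around the divisor $t_1=t_l$ is unipotent.
\end{lemma}
\begin{proof}
Let $t_1$ go once around $t_l$ inside a small closed disc $D$ centred at $t_l$. Partition the fibres of $\pi$ according to the set of $i$ with $x_i\in D$. The pieces are locally closed and form fibre bundles over the loop, so it suffices to treat one piece.

Its monodromy is obtained by rotating $t_1$ and the $x_i\in D$ rigidly about $t_l$, while the other coordinates stay fixed. After a full turn every point has returned to its place. The monodromy on cohomology is therefore induced by an automorphism of the local system $\cE$. This automorphism is the tensor product of transvections on the factors with both variables in $D$ and the identity on the other factors. Hence it is unipotent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{seed}]
We return to $\Q_p$-sheaves over $R$. Let $Y'=\Conf_{q_0}(C)$ be the slice $t_1=1$ of $Y_N$. The sheaf $\cR$ descends along the \'etale cover $Y'\to B=Y'/S_{q_0}$. The image of $\pi_1(Y'_{\bar\Q})$ is normal in $\pi_1(B)$, so the quotient $\cP$ descends as well. Define $\cF$ to be its pullback under
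\[C\longrightarrow B,\qquad s\longmapsto\{t: t^{q_0}=s\}.\]

Over $K$, consider the Galois cover $\Gm\smallsetminus\mu_{q_0}\to C$ given by $y\mapsto y^{-q_0}$. By invariance under scaling and permutations, $\cF$ and $\iota^*\cF$ pull back to the restrictions of $\cP$ and $\iota^*\cP$ to the curve
\[t_1=y,\qquad \{t_2,\dots,t_N\}=\mu_{q_0}.\]
The cover has $p$-power degree and is unramified over $1$. So the three conditions of Definition \ref{suitable} follow from Lemmas \ref{lisse}, \ref{unip} and \ref{big}.

By Lemma \ref{hyper}(3), the K\"unneth formula and base change, the pullback of $\cF$ to the finite \'etale cover $C\times_BY'$ is a subquotient of some $R^jf_!\Q_p$. Since $\cF$ is a summand of the direct image of this pullback, it is of geometric origin.
\end{proof}

\section{The stalks at roots of unity}\label{s4}

From now on $\cF$ is any suitable sheaf. We replace it by a lattice and extend it to $\mathbb G_{m,\Q}$ by direct image. Write $W_t$ for its stalk at $t$. The local monodromy at $1$ is unipotent, and it is nontrivial because the global monodromy is not abelian. So the integer $\delta=r-\op{rank}W_1$ satisfies $0<\delta<r$. When we speak of Lie algebras acting on lattices, we mean the action after inverting $p$.

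\subsection{Some Iwasawa modules}
Let $\cN$ be a constructible sheaf on $\Gm$, extended by zero to $\infty$. Put
\[\omega(\cN)=H^1(\PP^1_{\bar\Q}\smallsetminus\{0\},\cN),\qquad \omega_t(\cN)=H^1(\PP^1_{\bar\Q}\smallsetminus\{0,t\},\cN).\]
The first is Deligne's fibre functor for convolution; see \cite{Ka12}.

Join $\infty$ to the singular points $s\in\Gm$ of $\cN$ by disjoint arcs. Retracting onto this graph shows that the cohomology of $\PP^1\smallsetminus\{0\}$ is computed by the direct sum of the specialization maps $\cN_s\to\cN_\eta$ to the generic stalk, placed in degrees $0$ and $1$. For $\omega_t$, the arc to $t$ is replaced by a loop, which contributes $\cN_\eta$ in degree $1$.

Suppose that the stalks are free and that the specialization maps are split injective. Then the cohomology is concentrated in degree $1$, is free, and commutes with change of coefficient ring. Putting $\cN^{(t)}=\ker(\cN\to\cN_t)$, we obtain exact sequences
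\begin{gather}
0\to\cN_t\to\omega(\cN^{(t)})\to\omega(\cN)\to0,\label{shriek}\\
0\to\omega(\cN)\to\omega_t(\cN)\to(\cN_\eta)_{I_t}(-1)\to0.\label{star}
\end{gather}
Here $I_t$ is the inertia group at $t$, and in \eqref{star} we assume that $\cN_t=\cN_\eta^{I_t}$.

Let $\Lambda=\Z_p[[\Z_p(1)]]=\Z_p[[T]]$, where $z=1+T$ is the generator $(\zeta_{p^n})_n$. Let $\bL$ be the rank one $\Lambda$-sheaf on $\mathbb G_{m,K}$ attached to the tower of covers $[p^n]$. A compatible system of $p$-power roots of $t$ gives a basis $\epsilon_t$ of $\bL_t$. In particular $G$ acts trivially on $\bL_\zeta$ for $\zeta\in\mu_{p^\infty}$. For $t\neq1$ define
\[\bM=\omega(\cF\otimes\bL),\qquad \bE^!_t=\omega\big((\cF\otimes\bL)^{(t)}\big),\qquad\bE^*_t=\omega_t(\cF\otimes\bL).\]
The module $\bM$ is a Mellin transform in the sense of \cite{GL}, and is free of rank $\delta$ over $\Lambda$. We have exact sequences
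\[0\to W_t\otimes\bL_t\to\bE_t^!\to\bM\to0,\qquad 0\to\bM\to\bE^*_t\to W_t\otimes\bL_t\to0.\]
The situation is topologically locally trivial in $t$. So these are the stalks of exact sequences of lisse $\Lambda$-sheaves on $C_K$, in which $\bM$ is geometrically constant.

\begin{lemma}\label{modp}
For $g\in G$ and $\xi\in\mu_{p^\infty}$, the operator $(g-1)^r$ kills $W_\xi/p$ and $\bM/p$.
\end{lemma}
\begin{proof}
Over $K$, the sheaf $\cF/p$ has a filtration of length $r$ whose graded pieces are $\F_p$ or $\F_p^{(1)}$. This proves the claim for $W_\xi$. Tensoring with $\bL$ and applying $\omega$ turns the pieces into $0$ or $\bL_1/p$, on which $G$ acts trivially.
\end{proof}

\subsection{Separating the stalks}

\begin{lemma}\label{pairs}
For all but finitely many $\zeta\in\mu_{p^\infty}$, the following holds. For every $\xi\in\mu_{p^\infty}\smallsetminus\{1,\zeta\}$, the Lie algebra of the image of $G$ in $\op{GL}(W_\zeta)\times\op{GL}(W_\xi)$ contains $\fsl(W_\zeta)\times0$.
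\end{lemma}
\begin{proof}
If a compact subgroup of $\op{GL}_r(\Q_p)^2$ has Zariski dense image in $\op{PGL}_r^2$, its derived Lie algebra is $\fsl_r^2$. Apply Lemma \ref{special} to $\cF(x)\oplus\cF(y)$ on $C^2$. It gives the conclusion for all $(\zeta,\xi)$ outside finitely many points and finitely many torsion cosets of dimension one.

If such a coset meets $\mu_{p^\infty}^2$, we may parametrize it as $t\mapsto(\alpha t^a,\alpha't^b)$, with $\alpha,\alpha'\in\mu_{p^\infty}$ and $\gcd(a,b)=1$. Its points in $\mu_{p^\infty}^2$ are those with $t\in\mu_{p^\infty}$. If $a=0$, only one value of $\zeta$ is involved. If $b=0$, or if the monodromy on the coset is dense in $\op{PGL}_r^2$, then Lemma \ref{special} on the $t$-line leaves only finitely many exceptions.

In the remaining case, the Zariski closure is the graph of an automorphism of $\op{PGL}_r$. The two projective local systems then have the same singular points in $\Gm$. So the equations $\alpha t^a=1$ and $\alpha't^b=1$ have the same solutions. This forces $|a|=|b|=1$, and the coset is $x=y$ or $xy=1$. The first is excluded by $\xi\neq\zeta$, and the second by Definition \ref{suitable}(3).
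\end{proof}

Fix a power $\nu\geq3pr$ of $p$. If an operator satisfies $(g-1)^{3r}\equiv0\bmod p$, then $g^\nu\equiv1\bmod p^2$, and $\log g^\nu$ is defined. A \emph{Lie word} is an element of the free Lie algebra over $\Q_p$ on symbols $\log g^\nu$, for $g\in G$. By Lemma \ref{modp}, Lie words act on $\bM$ and on all the $W_\xi$.

\begin{proposition}\label{isolate}
Let $\zeta\neq1$ satisfy the conclusion of Lemma \ref{pairs}, and let $q$ be a power of $p$. For every $x\in\fsl(W_\zeta)$ there is a Lie word which acts as $x$ on $W_\zeta$, and as zero on $\bM$ and on $W_\xi$ for all $\xi\in\mu_q\smallsetminus\{\zeta\}$.
\end{proposition}
\begin{proof}
For each of the finitely many modules to be killed, consider the ideal of Lie words which kill it. Its image in $\mathfrak{gl}(W_\zeta)$ is central or contains $\fsl(W_\zeta)$. It suffices to exclude the first case. Indeed, $\fsl_r$ is perfect, and a bracket of ideals lies in their intersection. For $W_\xi$ with $\xi\neq1$, the first case is excluded by Lemma \ref{pairs}.

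Suppose that the first case occurs for $W_1$ or $\bM$. Then $\mathfrak s=\fsl_r(\Q_p)$ is a quotient of a $\Q_p$-Lie subalgebra $\mathfrak l\subset\mathfrak{gl}_d(F)$, where $F$ is a field and $d<r$. Put $n=r^2-1$, so that $n>d^2$. Take $x_1,\dots,x_n\in\mathfrak l$, and take $A_0,\dots,A_n$ in the associative algebra generated by $\op{ad}\mathfrak l$. The Capelli expression
\[\sum_{\sigma\in S_n}\op{sgn}(\sigma)\,A_0\op{ad}(x_{\sigma1})A_1\cdots\op{ad}(x_{\sigma n})A_n\]
is alternating and $F$-multilinear in the $x_i$. It therefore vanishes on $\mathfrak{gl}_d(F)$, and hence on $\mathfrak s$.

By Burnside's theorem, the $A_i$ may induce arbitrary endomorphisms of $\mathfrak s$. Let the $x_i$ map to a basis of $\mathfrak s$, and let the $A_i$ induce matrix units. We find that $\det\big(f_i(\op{ad}x_j)\big)=0$ for every choice of $n$ matrix entries $f_i$ on $\op{End}(\mathfrak s)$. This contradicts the linear independence of the $\op{ad}x_j$.
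\end{proof}

\subsection{Passing from one stalk to another}
Suppose that $a\in\Z_p[G]$ kills both $\bM$ and $W_\zeta$. Its action on $\bE^*_\zeta$ then induces a $\Lambda$-linear map $a^*:W_\zeta\otimes\bL_\zeta\to\bM$. Similarly, an element $b$ which kills $\bM$ and $W_{\zeta'}$ acts on $\bE^!_{\zeta'}$ through a map $b^!:\bM\to W_{\zeta'}\otimes\bL_{\zeta'}$.

\begin{proposition}\label{cocycle}
There are an integer $\kappa\geq0$ and a nonzero matrix $\beta\in M_r(\Z_p)$ with the following property. For all $\zeta,\zeta'\in\mu_{p^\infty}$ outside a finite set, there are $a,b\in\Z_p[G]$ as above such that the matrix $\mu(z)\in M_r(\Lambda)$ of $b^!a^*$ satisfies
\[\mu(z)\equiv\beta T^\kappa\pmod{T^{\kappa+1}}.\]
The matrix is taken with respect to $\epsilon_\zeta,\epsilon_{\zeta'}$ and suitable bases of $W_\zeta,W_{\zeta'}$.
\end{proposition}
\begin{proof}
We begin with the geometric analogue. Let $\Pi=\pi_1(\widetilde C_{\bar\Q})$. It acts trivially on $\bM$ and $\bL$, and absolutely irreducibly on $W\otimes\Q_p$, where $W$ is the stalk of $\cF$ at the base point. Let $J\subset\Z_p[\Pi]$ be the annihilator of $W\oplus\Z_p$. We claim that $b_0^!a_0^*\neq0$ for some $a_0,b_0\in J$.

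To see this, specialize $\Lambda$ to a field by a character $\psi$ of finite order. Choose $\psi$ so that $\cN=\cF\otimes\bL_\psi$ does not have the eigenvalue $1$ at $0$ or at $\infty$. Then $\bM_\psi=H^1(\Gm,\cN)$ is nonzero and injects into $H^1(C,\cN)$. Since $W^\Pi=0$, it even injects into $H^1(\Pi,\cN)$.

An element $y\in\bM_\psi$ is an $\cN$-torsor, and its inverse image in $\bE^!_{t,\psi}$ is the stalk of this torsor at $t$. So for $y\neq0$, the inverse image of the line spanned by $y$ is a nonsplit extension of $\Pi$-modules. The algebra $(\Z_p[\Pi]/J)[1/p]$ is semisimple, so $J$ does not kill this extension. Hence $b_0^!y\neq0$ for some $b_0\in J$.

By Poincar\'e duality, $\bE^*_\psi$ is dual to the sheaf $\bE^!$ formed with $\cN^\vee$. It is therefore also nonsplit, and $a_0^*$ is nonzero at $\psi$ for some $a_0\in J$. This proves the claim. Write
\[b_0^!a_0^*\equiv\beta_0T^\kappa\pmod{T^{\kappa+1}},\qquad\beta_0\neq0.\]

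The sheaves $\bE^*/T^{\kappa+1}$ and $\bE^!/T^{\kappa+1}$ are pro-$p$ by Lemma \ref{modp}. Apply Lemma \ref{special} to them, and identify stalks by paths in $\widetilde C$. For $\zeta,\zeta'$ outside a finite set, we obtain $a_1,b_1\in\Z_p[G]$ which act on $\bE^*_\zeta/T^{\kappa+1}$ and $\bE^!_{\zeta'}/T^{\kappa+1}$ exactly as $a_0$ and $b_0$ do. In particular they kill $W_\zeta$ and $W_{\zeta'}$ respectively.

It remains to kill all of $\bM$, at a cost independent of $\zeta$ and $\zeta'$. By the Amitsur--Levitzki theorem \cite{AL}, the standard polynomial of degree $2\delta$ vanishes on $M_\delta(\Lambda)$ and not on $M_r(\Q_p)$. Its values generate a nonzero ideal in the order $\op{im}(\Z_p[\Pi]\to\op{End}W)$. This ideal contains some $p^c$. The image of $\Z_p[G]$ in $\op{End}W_\zeta$ contains the same order. Hence there is $u\in\Z_p[G]$ which kills $\bM$ and acts as $p^c$ on $W_\zeta$. Choose $u'$ in the same way for $\zeta'$. Then $a=a_1u$ and $b=u'b_1$ have the required properties, with $\beta=p^{2c}\beta_0$.
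\end{proof}

\section{Congruences modulo a large power of $p$}\label{s5}

View $\Lambda$ as the space of measures on $\Z_p$. Let $\lambda_\infty:\Lambda\to\Z_p$ be the continuous linear form with
\[\lambda_\infty(z^j)=\begin{cases}-1/j&\text{if }p\nmid j,\\ 0&\text{if }p\mid j.\end{cases}\]
For $M\geq2$ put $\cG_M=\cH(p,p^{M-1})$. In its generic stalk, let $v$ span the image of $\gamma_1-1$, and put $L=\Z_p[\gamma_0]v$. This is a lattice, by irreducibility. It is a $\Lambda$-module, with $z$ acting as $\gamma_0$.

\begin{lemma}\label{lattice}
There is a surjective linear form $\lambda:L\to\Z_p$ such that
\[\gamma_1y=y+p^M\lambda(y)v,\qquad \lambda(fv)\equiv\lambda_\infty(f)\pmod{p^{M-1}}\]
for $y\in L$ and $f\in\Lambda$. The lattice $L$ is stable under $\pi_1(C)$.
\end{lemma}
\begin{proof}
Write $\gamma_1y=y+\ell(y)v$. The determinant formula for a perturbation of rank one gives
\[1-\sum_{j\geq1}\ell(\gamma_0^jv)X^j=\frac{\det(1-X\gamma_1\gamma_0)}{\det(1-X\gamma_0)}=\Big(\frac{1-X^p}{(1-X)^p}\Big)^{p^{M-1}}=\exp\Big(p^M\sum_{p\nmid j}\frac{X^j}{j}\Big).\]
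The terms of order at least two in the exponential series are divisible by $p^{2M-1}$. This proves the assertions on $\lambda=p^{-M}\ell$.

It follows that $L$ is the module generated by $v$ under the geometric fundamental group. A decomposition group at $1$ preserves the line $\Q_pv$, and by compactness it preserves $\Z_pv$. So it preserves $L$ as well.
\end{proof}

We use $L$ to regard $\cG_M$ as a $\Z_p$-sheaf, and extend it to $\mathbb G_{m,\Q}$ by direct image. Its stalk at $1$ is $\ker\lambda$. From now on, a bar over a module or a sheaf denotes reduction modulo $p^M$.

The loop $\gamma_1$ acts trivially on $\bar L$. By purity of the branch locus, the reduction of $\cG_M|_C$ extends to a lisse sheaf $\cL$ on $\mathbb G_{m,R}$. On $\mathbb G_{m,\Q}$ there is an exact sequence
\begin{equation}\label{GL}
0\to\bar\cG_M\to\cL\xrightarrow{\ \lambda\ }(\Z/p^M)_{\{1\}}\to0,
\end{equation}
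where $\GQ$ acts on the last term by some character.

The group $\GQ$ acts on the line spanned by $v$ in $\cL_1=\bar L$ by a character unramified outside $\{p,\infty\}$. By the Kronecker--Weber theorem, $G$ fixes $v$. The action of $G$ commutes with $\gamma_0$, so it is trivial on $\bar L$. Hence $\cL=\bL\otimes_\Lambda\bar L$ over $K$.

Let $q>1$ be a power of $p$. Write $\bar L_q$ for the module $\bar L$ on which $z$ acts as $z^q$. Then $[q]^*\cL=\bL\otimes_\Lambda\bar L_q$. For $\zeta=\zeta_q^j$, take $\epsilon_\zeta=(\zeta_{qp^n}^j)_n$. Its $q$-th power is the system $z^j$. So on stalks the identification reads
\begin{equation}\label{twist}
\bL_\zeta\otimes_\Lambda\bar L_q\xrightarrow{\ \sim\ }\cL_1=\bar L,\qquad\epsilon_\zeta\otimes y\longmapsto z^jy.
\end{equation}

Our main object is the $\GQ$-lattice
\[V=\omega(\cF\otimes[q]^*\cG_M).\]

\begin{proposition}\label{structure}
\begin{enumerate}
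\item There is an exact sequence of $G$-modules, free over $\Z/p^M$,
\[0\to\bigoplus_{\xi\in\mu_q}\bar W_\xi\to\bar V\to\bM\otimes_\Lambda\bar L_q\to0.\]
An element $\sigma\in\GQ$ maps $\bar W_\xi$ to $\bar W_{\sigma\xi}$.
\item For $\zeta\in\mu_q\smallsetminus\{1\}$, the quotient of $\bar V$ by $\bigoplus_{\xi\neq\zeta}\bar W_\xi$ is the pushout of $\bE^!_\zeta\otimes_\Lambda\bar L_q$ along $1\otimes\lambda:W_\zeta\otimes\bar L\to\bar W_\zeta$.
\item For $\zeta\in\mu_q\smallsetminus\{1\}$, there is a $G$-stable lattice $V^\zeta\supset V$ in $V\otimes\Q_p$ with $V^\zeta/V\simeq\bar W_\zeta$. The map $V\to\bM\otimes_\Lambda\bar L_q$ extends to an equivariant map $V^\zeta\to\bE^*_\zeta\otimes_\Lambda\bar L_q$. The induced map $\bar W_\zeta\to W_\zeta\otimes\bar L$ on quotients is $w\mapsto w\otimes v$.
\end{enumerate}
\end{proposition}
\begin{proof}
Pull back \eqref{GL} by $[q]$, tensor with $\cF$, and take cohomology. This gives (1).

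The quotient in (2) is obtained by applying $\omega$ to the kernel of $\cF\otimes[q]^*\cL\to\bar W_\zeta$. This kernel contains $(\cF\otimes[q]^*\cL)^{(\zeta)}$, so (2) follows from \eqref{shriek}.

For (3), note that $(\gamma_1-1)L=p^M\Z_pv$. So \eqref{star} gives
\[0\to V\to\omega_\zeta(\cF\otimes[q]^*\cG_M)\to W_\zeta\otimes(L/p^M\Z_pv)\to0.\]
The middle term is free over $\Z_p$. Let $V^\zeta$ be the inverse image of the torsion submodule $W_\zeta\otimes(\Z_pv/p^M\Z_pv)$. The map $\cG_M\to\cL$ induces the required map, by the functoriality of \eqref{star}.
\end{proof}

\section{Controlling the Lie algebra of the image}\label{s6}

Choose a power $q_1$ of $p$ such that $\mu_{q_1}$ contains the exceptions in Lemma \ref{pairs} and Proposition \ref{cocycle}. Fix a power $q$ of $p$ with
\begin{equation}\label{choice}
q>pq_1,\qquad \kappa!\,\beta\not\equiv0\pmod q,
\end{equation}
and put $Z=\mu_q\smallsetminus\mu_{q_1}$. We now let $M$ tend to infinity. Write $\mathbf V=V\otimes\Q_p$. Let $\g\subset\op{End}\mathbf V$ be the Lie algebra of the image of $G$, and let $A\supset\g$ be the $\Q_p$-algebra generated by this image.

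The rank of $V$ grows with $M$, so we must keep track of denominators. An operator depending on $M$ is \emph{bounded} on a lattice if $p^c$ times it preserves the lattice, for some $c$ independent of $M$. It is $O(p^M)$ if $p^{-M}$ times it is bounded. An identity in a module killed by $p^M$ \emph{holds up to $O(p^M)$} if it holds after multiplication by such a $p^c$.

By Lemma \ref{modp} and Proposition \ref{structure}, $(g-1)^{3r}$ kills $V/p$ and $V^\zeta/p$ for $g\in G$. So $\log g^\nu$ is a power series with integral coefficients in the integral operator $(g^\nu-1)/p^2$. It follows that a fixed Lie word defines an element of $\g$ which is bounded on $V$ and on each $V^\zeta$. Up to $O(p^M)$, it commutes with the maps in Proposition \ref{structure}(1) and with $V^\zeta\to\bar W_\zeta$.

\begin{proposition}\label{idem}
Let $\zeta\in Z$. For large $M$ there is an idempotent $e_\zeta\in A$ of rank $r$, bounded on $V$ and $V^\zeta$, with the following properties.
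\begin{enumerate}
\item Up to $O(p^M)$, it projects $\bar V$ onto $\bar W_\zeta$, kills $\bar W_\xi$ for $\xi\neq\zeta$, and is the identity on $V^\zeta/V$.
\item The Lie algebra $\g$ contains $\fsl(e_\zeta\mathbf V)$, acting as zero on $\ker e_\zeta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $r\geq3$, there are $\alpha_1,\dots,\alpha_r\in\Z_p$ with sum zero such that the numbers $0$, $\pm\alpha_i$ and $\alpha_i-\alpha_j$ (for $i\neq j$) are pairwise distinct. Choose a basis $w_1,\dots,w_r$ of $W_\zeta$. Let $X$ be the Lie word given by Proposition \ref{isolate} for $\op{diag}(\alpha_1,\dots,\alpha_r)$.

Up to $O(p^M)$, the operator $X$ maps $\bar V$ into $\bigoplus\bar W_\xi$, and $X^2$ maps it into $\bar W_\zeta$. Put $f(Y)=Y^2\prod(Y-\alpha_i)$. Then $f(X)=O(p^M)$ on $V$. Also $p^cf(X)$ maps $V^\zeta$ into $V$ for a fixed $c$. So $f(X)^2=O(p^M)$ on $V^\zeta$.

Let $P_i\in\Q_p[Y]$ represent the idempotent of $\Q_p[Y]/(f^2)$ belonging to the root $\alpha_i$. On both lattices, $P_i(X)$ is bounded and $P_i(X)^2-P_i(X)=O(p^M)$. For large $M$, the iteration $P\mapsto3P^2-2P^3$ converges to an idempotent
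\[e_i=P_i(X)+O(p^M)\in\Q_p[X].\]
For $i\neq j$ the product $e_ie_j$ is an idempotent which is $O(p^M)$, so it vanishes. Up to $O(p^M)$, the operator $e_i$ fixes $w_i$ and maps $\bar V$ into the line spanned by $w_i$. Applying this to the saturated sublattice $V\cap e_i\mathbf V$ shows that $e_i$ has rank one. Put $e_\zeta=\sum e_i$. Then (1) holds.

The eigenvalue $\alpha_i'$ of $X$ on $e_i\mathbf V$ tends to $\alpha_i$. The eigenvalues on $\ker e_\zeta$ tend uniformly to zero, because $X^2(1-e_\zeta)=O(p^M)$. So for large $M$ and $i\neq j$, the number $\alpha'_i-\alpha'_j$ is a simple eigenvalue of $\op{ad}X$ on $\op{End}\mathbf V$. Its spectral projector is $Y\mapsto e_iYe_j$. This projector is a polynomial in $\op{ad}X$, so it preserves $\g$.

Take for $Y$ a Lie word which sends $w_j$ to $w_i$ in $W_\zeta$. Then $e_iYe_j$ does the same up to $O(p^M)$, so it is nonzero. Hence $\g$ contains the lines $e_i\op{End}(\mathbf V)e_j$ for all $i\neq j$. They generate $\fsl(e_\zeta\mathbf V)$.
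\end{proof}

\begin{lemma}\label{linalg}
Let $U=W\oplus U'$ be a $\Q_p$-vector space with $\dim W\geq3$. If an irreducible Lie subalgebra $\mathfrak h\subset\mathfrak{gl}(U)$ contains $\fsl(W)$, acting as zero on $U'$, then it contains $\fsl(U)$.
\end{lemma}
\begin{proof}
Decompose $\mathfrak h$ into isotypic components under $\fsl(W)$. Since $W\not\simeq W^\vee$, we get
\[\mathfrak h=\fsl(W)\oplus(B\otimes W^\vee)\oplus(W\otimes B')\oplus\mathfrak h_0,\]
where $B\subset U'$, $B'\subset U'^\vee$, and $\mathfrak h_0$ is block diagonal and preserves $B$ and $B'$. The subspace $W\oplus B$ is $\mathfrak h$-stable, so $B=U'$. Dually, $B'=U'^\vee$. These components generate $\fsl(U)$.
\end{proof}

Let $\mathbf V^{\rm ss}$ be the semisimplification of $\mathbf V$ as a $\GQ$-module. Since $\GQ$ normalizes $\g$, the action of $\g$ on $\mathbf V^{\rm ss}$ is semisimple, and $\GQ$ permutes the isotypic components.

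The subalgebra $\fsl(e_\zeta\mathbf V)$ acts as one copy of its standard representation plus a trivial representation. So it acts nontrivially on exactly one isotypic component $U_\zeta$, and $U_\zeta$ is a simple $\g$-module. The idempotent $e_\zeta$ kills all the other components. By Lemma \ref{linalg}, the image of $\g$ in $\mathfrak{gl}(U_\zeta)$ contains $\fsl(U_\zeta)$.

\begin{lemma}\label{permute}
For large $M$ we have $\sigma U_\zeta=U_{\sigma\zeta}$ for all $\sigma\in\GQ$ and $\zeta\in Z$.
\end{lemma}
\begin{proof}
Put $e'=\sigma e_\zeta\sigma^{-1}$ and $e=e_{\sigma\zeta}$. Up to $O(p^M)$, both project $\bar V$ onto $\bar W_{\sigma\zeta}$. The implied constants do not depend on $\sigma$, because $\sigma$ preserves $V$. So $ee'e=e+O(p^M)$, and $ee'e$ is not nilpotent. If $\sigma U_\zeta\neq U_{\sigma\zeta}$, then $ee'e$ would kill $\mathbf V^{\rm ss}$, and would thus be nilpotent.
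\end{proof}

\section{Proof of the main result}\label{s7}

So far, the sum of the $U_\zeta$ could be induced from cyclotomic fields. The next proposition rules this out.

\begin{proposition}\label{glue}
Let $\zeta,\zeta'\in Z$ be such that $\zeta'/\zeta$ has order $q$. For large $M$ we have $U_\zeta=U_{\zeta'}$.
\end{proposition}
\begin{proof}
Write $\zeta=\zeta_q^j$ and $\zeta'=\zeta_q^{j'}$, so that $d=j'-j$ is prime to $p$. Let $a$, $b$ and $\mu$ be as in Proposition \ref{cocycle}. They do not depend on $M$. We first show that the matrix
\[\theta=\lambda_\infty\big(z^d\mu(z^q)\big)\]
is nonzero. For $p\nmid i$ and $n\geq0$, taking iterated differences of $1/x$ gives
\[\lambda_\infty\big(z^i(z^q-1)^n\big)=\frac{(-1)^{n+1}\,n!\,q^n}{i(i+q)\cdots(i+nq)}.\]
For $p\mid i$ the left side vanishes. So $\lambda_\infty$ maps $(z^q-1)^{\kappa+1}\Lambda$ into $q^{\kappa+1}\Z_p$. It follows that $\theta$ is congruent modulo $q^{\kappa+1}$ to a unit times $\kappa!\,q^\kappa\beta$. By \eqref{choice}, $\theta\neq0$.

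Choose $w\in W_\zeta$ with $\theta w\neq0$. Lift it to $V^\zeta$ and apply $p^ce_\zeta$, with $c$ large and independent of $M$. We obtain $x\in V^\zeta\cap e_\zeta\mathbf V$ whose image in $V^\zeta/V$ is $p^cw$.

Since $a$ kills $W_\zeta$, the vector $ax$ lies in $V$. By Proposition \ref{structure}(3) and \eqref{twist}, its image in $\bM\otimes_\Lambda\bar L_q$ is
\[p^c\,a^*(w\otimes\epsilon_\zeta)\otimes z^{-j}v.\]
Since $b$ kills $\bM$, the image of $bax$ in $\bar V$ lies in $\bigoplus\bar W_\xi$. By Proposition \ref{structure}(2) and \eqref{twist}, its component in $\bar W_{\zeta'}$ is
\[p^c\,\lambda\big(z^{j'-j}\mu(z^q)v\big)\,w.\]
By Lemma \ref{lattice}, this is congruent to $p^c\theta w$ modulo $p^{M-1}$. So $e_{\zeta'}bax=p^c\theta w$ up to $O(p^M)$. For large $M$ this shows that $e_{\zeta'}Ae_\zeta\neq0$. By symmetry, $e_\zeta Ae_{\zeta'}\neq0$.

By Proposition \ref{idem}(2), the algebra $e_\zeta Ae_\zeta$ is all of $\op{End}(e_\zeta\mathbf V)$, and likewise for $\zeta'$. So $e_{\zeta'}Ae_\zeta$ and $e_\zeta Ae_{\zeta'}$ are the full spaces of linear maps between $e_\zeta\mathbf V$ and $e_{\zeta'}\mathbf V$. In particular $e_\zeta\in Ae_{\zeta'}A$.

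By Lemma \ref{permute}, $U_\zeta$ is stable under $G$, and hence under $A$. As $e_\zeta$ does not kill $U_\zeta$, neither does $e_{\zeta'}$. Therefore $U_\zeta=U_{\zeta'}$.
\end{proof}

We can now state our substitute for Hilbert's irreducibility theorem.

\begin{theorem}\label{hilbert}
Let $\cF$ be a suitable sheaf of rank $r$. There is a constant $q_1$ with the following property. For every sufficiently large power $q$ of $p$, and every $M$ sufficiently large in terms of $q$, the representation
\[H^1_c\big((\Gm\smallsetminus\mu_q)_{\bar\Q},\ \cF\otimes[q]^*\cG_M\big)\otimes\Q_p\]
of $\GQ$ is unramified outside $\{p,\infty\}$ and has a composition factor $U$ of dimension at least $r(q-q_1)$ on which the image of $G$ contains an open subgroup of $\op{SL}(U)$.
\end{theorem}
\begin{proof}
The scheme $\mu_q$ is \'etale over $R$, so the assertion on ramification follows from Lemma \ref{lisse}.

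Let $q$ satisfy \eqref{choice}. Proposition \ref{glue} applies to any two elements of $Z$ lying in different cosets of $\mu_{q/p}$, and every coset meets $Z$. So for large $M$ all the $U_\zeta$ are equal to one space $U$. By Lemma \ref{permute} it is $\GQ$-stable. It is thus a composition factor of $\mathbf V$, and the Lie algebra of $G$ acting on it contains $\fsl(U)$.

We have $e_\zeta e_{\zeta'}=O(p^M)$ for $\zeta\neq\zeta'$. So the spaces $e_\zeta\mathbf V$ are independent, and $\sum_{\zeta\in Z}e_\zeta$ is invertible on their sum. This operator therefore has at least $r|Z|$ nonzero eigenvalues, counted with multiplicity. It kills the other components of $\mathbf V^{\rm ss}$, so $\dim U\geq r(q-q_1)$.

It remains to compare $\mathbf V$ with compactly supported cohomology. Put $\cN=\cF\otimes[q]^*\cG_M\otimes\Q_p$. The natural map $H^1_c(\Gm\smallsetminus\mu_q,\cN)\to H^1_c(\Gm,\cN)$ is onto. The cokernel of $H^1_c(\Gm,\cN)\to\mathbf V$ injects into the coinvariants of the inertia group at $0$. There $[q]^*\cG_M$ has a single Jordan block, so these coinvariants have dimension at most $r$. Since $\dim U>r$, the representation $U$ is a composition factor of $H^1_c(\Gm\smallsetminus\mu_q,\cN)$.
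\end{proof}

\begin{theorem}\label{main thm}
Let $p$ be a prime. For infinitely many $n$ there is a continuous representation $\rho:\GQ\to\op{GL}_n(\Z_p)$ which has open image, is unramified outside $\{p,\infty\}$, and comes from geometry.
\end{theorem}
\begin{proof}
Apply Theorem \ref{hilbert} to the sheaf $\cF$ of Proposition \ref{seed}. Let $\rho$ be the action of $\GQ$ on a stable lattice in $U$. It is unramified outside $\{p,\infty\}$, and its dimension $n$ tends to infinity with $q$.

By Lemma \ref{hyper}(3) and the K\"unneth formula, $\cF\otimes[q]^*\cG_M$ is of geometric origin. By Lemma \ref{geometric}, $U$ is a subquotient of $H^w(X_{\bar\Q},\Q_p)$ for a smooth projective variety $X/\Q$.

The image of $\rho$ contains an open subgroup of $\op{SL}_n(\Z_p)$. In particular it is infinite, so $w>0$. By the Weil conjectures, $\det\rho$ then has infinite order. Hence the image of $\rho$ is open in $\op{GL}_n(\Z_p)$.
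\end{proof}

\end{document}
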